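# Deterministic Cooling and $2^{O^*(n^{2/3})}$ Algorithms for the Volume and Gaussian Volume of a Polytope

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic algorithm that estimates the volume of any polytope in $\mathbb R^n$, described by $m$ inequalities, to relative error $\varepsilon$. Its running time is $\exp(O(n^{2/3}\log^7(m/\varepsilon)))$ times a polynomial in the input length. The exponential lower bounds for deterministic algorithms in the oracle model therefore do not extend to explicit polytopes. The same bound holds for the Gaussian volume of a polyhedron containing the unit ball and for counting linear extensions.

The algorithm splits the polytope into subexponentially many smooth logconcave pieces. It integrates each piece by Gaussian cooling, using a walk driven by pseudorandom noise.

## 1 Introduction

Volume computation is the standard example of a problem where randomness provably helps. Dyer, Frieze and Kannan [DFK91] gave a randomized polynomial-time approximation scheme for convex bodies with a membership oracle. A long sequence of improvements led to the Gaussian cooling algorithm of Cousins and Vempala [CV18], which makes $O^*(n^3)$ queries to a well-rounded body. (The notation $O^*$ hides logarithmic factors and the dependence on the error.) In contrast, a deterministic oracle algorithm needs exponentially many queries even for a constant factor [Ele86, BF87].

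These lower bounds say nothing about a polytope given by its inequalities. Exact computation is #P-hard there [DF88], and triangulation takes time $m^{O(n)}$. Narayanan and Srivastava [NS25] record $\exp(O(n\log n))$ as the best deterministic polynomial-time approximation factor for general polytopes. Dadush and Vempala [DV13] obtain a factor $(1+\varepsilon)^n$ for symmetric bodies in time $(1/\varepsilon)^{O(n)}$.

More is known in special cases, including knapsack polytopes [AK16, Gun26], low-codimension sections of the orthant [BR24] and truncated matching polytopes [GN25]. Pseudorandom generators for intersections of halfspaces [HKM12, CDS19] give additive estimates, whereas the measures needed here are exponentially small. We know of no published deterministic algorithm that approximates the volume of a general polytope within a constant factor in time $2^{o(n)}$.

Our main result is such an algorithm. It rests on three observations.

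1. For potentials that are sums of exponentials, the Langevin walk is a very smooth function of its noise. If each exponent has standard deviation at most $\beta$, then $O^*(\beta^2)$ random bits suffice to simulate the walk for polylogarithmic time.
2. By isoperimetry, polylogarithmic time is enough to converge from a good starting point. Such a point can be maintained deterministically during cooling.
3. A typical point of a polytope lies within distance $1/\beta$ of only $O^*(n/\beta)$ essentially independent facets. After guessing these facets, we can smooth all the others.

The exponents $\beta^2$ and $n/\beta$ balance at $\beta=n^{1/3}$.

The problems are as follows. In both, $P=\{x\in\mathbb R^n:Ax\le b\}$ is given by $m>n$ rational inequalities of total bit length $\langle P\rangle$, and $0<\varepsilon<1/2$.

**Problem 1.1 (Volume).** For bounded, full-dimensional $P$, deterministically compute $\operatorname{vol}(P)$ to relative error $\varepsilon$.

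**Problem 1.2 (Gaussian volume).** For $P$ containing the unit ball, deterministically compute its standard Gaussian measure to relative error $\varepsilon$.

### 1.1 Main results

**Theorem 1.1.** *Problem 1.1 can be solved in time*
$$\exp\big(O(n^{2/3}\log^7(m/\varepsilon))\big)\cdot\langle P\rangle^{O(1)}.$$

No roundness or nondegeneracy is assumed.

**Theorem 1.2.** *Problem 1.2 can be solved within the same time bound.*

The number of linear extensions of a poset is $n!$ times the volume of its order polytope [Sta86]. This gives the following.

**Corollary 1.3.** *The number of linear extensions of any $n$-element poset can be estimated deterministically to relative error $\varepsilon$ in time $\exp(O(n^{2/3}\log^7(n/\varepsilon)))$.*

Both theorems use an integration algorithm. An *exponential potential of size $N$* is a function
$$U(x)=\sum_j c_je^{v_j\cdot x}-\theta\cdot x,\qquad c_j\ge0,$$
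for which $n$, the number of terms, every $c_j$, every $\|v_j\|$ and $\|\theta\|$ are at most $N$. We always take $N$ larger than a suitable absolute constant. Let
$$Z(q)=\int e^{-U(x)-q\|x\|^2/2}\,dx,$$
and let $\mu_q$ be the corresponding probability measure. We say that $U$ has *width* $\beta$ if $\operatorname{Var}_{\mu_q}(v_j\cdot X)\le\beta^2$ for all $j$ and all $q\ge1/N$.

**Theorem 1.4.** *Given an exponential potential of size $N$ and width $\beta\in[1,N]$, one can deterministically compute $\log Z(1/N)$ to additive error $1/N$ in time $\exp(O(\beta^2\log^7N))$.*

## 2 Algorithm

Write the constraints as $s_i(x)=b_i-a_i\cdot x\ge0$ with $\|a_i\|=1$. Call $P$ *near-isotropic* if $0\in P$ and a uniform point $X\in P$ satisfies
$$\|\mathbb EX\|\le C_0,\qquad I/C_0\preceq\operatorname{Cov}X\preceq C_0I,$$
for a fixed large constant $C_0$. Section 7.3 shows how to reach this position. In it, $P$ lies in the ball of radius $R=C_1n$ about the origin. Set
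$$\eta=\frac{\varepsilon}{10mR},\quad M=\lceil\eta^{-4}\rceil,\quad N=\lceil\eta^{-8}\rceil,\quad\Lambda=\lceil C_2\log(1/\eta)\rceil,$$
$$k=\lceil n^{2/3}\Lambda^5\rceil,\qquad\delta=\frac{c_1k}{4n\Lambda^2}.$$
Here $C_1,C_2$ are large constants and $c_1\le1$ comes from Lemma 7.1.

The polytope is split by a randomized test. The algorithm never runs this test. It enumerates the possible *transcripts*, which are the lists of counts drawn.

> **Test**$(x)$. Start with $S=\emptyset$. For $i=1,\dots,m$:
>
> 1. Set $Q=I+\eta^{-2}\sum_{j\in S}a_ja_j^T$, $\ d_i=Q^{-1}a_i$ and $\rho_i=(\eta^2+a_i\cdot d_i)^{1/2}$.
> 2. *(Slabs.)* For $l=\lceil\log_2R\rceil,\dots,0$, draw two Poisson counts with means $(\eta/e)\exp\big(\pm d_i\cdot x/(2^l\Lambda^2\rho_i)\big)$. Leave this loop after the first pair containing a nonzero count.
> 3. *(Wall.)* Draw a Poisson count with mean $M\exp(-s_i(x)/(\delta\rho_i))$.
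> 4. *(Pin.)* If step 2 or 3 gave a nonzero count, add $i$ to $S$ and draw two Poisson counts with means $(R/\eta)^2\exp(\pm a_i\cdot x/R)$.
>
> Accept if $|S|\le4k\Lambda$, all wall counts are at most $M$, and all counts are at most $\eta^{-5}$.

Every mean is the exponential of an affine function of $x$. The probability $\pi_\omega(x)$ of a transcript $\omega$ is therefore a known constant times $e^{-U_\omega(x)}$, for an exponential potential $U_\omega$.

> **Volume**$(P,\varepsilon)$.
>
> 1. If $k>n/8$, compute the volume exactly by triangulation.
> 2. Otherwise, for each accepting transcript $\omega$, estimate $\int\pi_\omega(x)e^{-\|x\|^2/(2N)}dx$ by Theorem 1.4. Return the sum.

Each integral is computed by lowering $q$ from $N^{10}$ to $1/N$. At each stage we use the following walk for the current potential $V$, in coordinates where the covariance is approximately the identity.

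> **Walk**$(x,w)$. Set $X_0=x$. For $t=1,\dots,T$, solve
> $$X_t+h\nabla V(X_t)=X_{t-1}+\sqrt{2h}\,w_t.\tag{1}$$
> Return $F(x,w)=X_T$.

Each step of (1) is a convex minimization. We describe the algorithms in real arithmetic. The estimates below tolerate inverse-polynomial perturbations, so polynomially many bits of precision suffice.

## 3 Outline of analysis

### 3.1 Outline of sampling analysis

Section 5 shows that two stationary Langevin diffusions with common noise approach each other at the Poincaré rate. After polylogarithmic time, the position depends almost entirely on the noise.

We replace the noise by a normalized sum of Gaussian vectors with limited independence. This is Kane's generator [Kan11]. We analyze it one summand at a time, as in work on polynomial threshold functions [Kan11, OST20, KM22].

Our function is not a polynomial, so an extra argument is needed. We approximate the whole trajectory by polynomials and check that they nearly satisfy (1). This check involves only low moments, so it remains valid for pseudorandom noise. Convexity then forces the true trajectory to stay near the polynomial one.

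To maintain a good starting point, we show that most endpoints of the pseudorandom walk are better starting points than the one we began with. A majority vote identifies one.

### 3.2 Outline of volume analysis

The acceptance probability of the test approximates the indicator of $P$. Slabs and pins keep the width of every $U_\omega$ at $O(n^{1/3})$.

The main task is to show that $S$ is usually small. Many nearly parallel constraints can be almost tight at once, so counting nearby facets does not suffice. We instead bound determinants of nearby facet normals, using the barycentric subdivision of $P$.

## 4 Preliminaries

Tensor norms are Hilbert–Schmidt norms, $\|\cdot\|_r$ is the $L^r$ norm, and $G$ is a standard Gaussian vector. The letters $c,C$ denote positive absolute constants.

We use the following standard facts; see [BL76, KLS95, LV07].

- A real logconcave variable $Y$ with variance $\sigma^2$ has maximum density between $1/(\sqrt{12}\sigma)$ and $1/\sigma$, and $\Pr(Y\ge\mathbb EY)\ge1/e$.
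- If also $Y\ge0$, then $\mathbb EY^p\le p!(\mathbb EY)^p$. Hence $\sigma\le\mathbb EY$ and $\Pr(Y>t\,\mathbb EY)\le2e^{-t/2}$.
- An isotropic convex body lies in the ball of radius $n+1$.
- For a density proportional to $e^{-V}$ with $\nabla^2V\succeq H\succ0$, the Cramér–Rao and Brascamp–Lieb inequalities give $(\mathbb E\nabla^2V)^{-1}\preceq\operatorname{Cov}\preceq H^{-1}$.

We also need three deeper results.

**Theorem 4.1** ([Kla23, KL25a, KL25b]). *Let $X$ be an isotropic logconcave vector in $\mathbb R^n$.*

1. *Its Poincaré constant is at most $C\log(n+1)$.*
2. *Its density is at most $C^n$.*
3. *Let $B_t$ be an independent Brownian motion and $A_t=\operatorname{Cov}(X\mid tX+B_t)$. For $t\le c/\log^2(n+1)$, we have $A_s\preceq2I$ for all $s\le t$ with probability at least $1-e^{-c/t}$.*

**Lemma 4.2.** *Suppose logconcave probability measures satisfy $\mu\le B\mu'$. For every linear $f$,*
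$$\frac{\operatorname{Var}_{\mu'}f}{12B^2}\le\operatorname{Var}_\mu f\le\mathbb E_\mu(f-\mathbb E_{\mu'}f)^2\le B\operatorname{Var}_{\mu'}f.$$

**Proof.** For the first inequality, compare the maximum densities of $f$. The others are immediate. ∎

**Lemma 4.3.** *Let $U$ have size $N$ and put $D(x)=\sum_jc_je^{v_j\cdot x}$. For $q\ge1/N$,*
$$\Pr_{\mu_q}\big(D(X)+\|X\|^2/(4N)>4N^3+t\big)\le e^{-t/2}.$$
*In particular $\mathbb ED\le5N^3$, $\mathbb E\|X\|^2\le20N^4$, and $(q+5N^5)^{-1}I\preceq\operatorname{Cov}\mu_q\preceq q^{-1}I$.*

**Proof.** Let $V=U+q\|x\|^2/2$. Dilating by 2 about its minimizer and using convexity gives $\mathbb Ee^{(V-\min V)/2}\le2^n$. Also $\min V\le V(0)\le N^2$ and $V\ge D+\|x\|^2/(4N)-N^3$. Markov's inequality gives the tail bound. The rest follows, since $\nabla^2U\preceq N^2D\cdot I$. ∎

On Gaussian space we use three facts [Jan97].

- The part of $f$ of Hermite degree at least $p$ has squared norm at most $\mathbb E\|\nabla^pf\|^2/p!$.
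- A polynomial of degree $p$ satisfies $\|f\|_r\le(r-1)^{p/2}\|f\|_2$ for $r\ge2$.
- A centered $\alpha$-Lipschitz function satisfies $\mathbb Ee^{tf}\le e^{t^2\alpha^2/2}$.

## 5 Isoperimetry

The next theorem converts a Poincaré inequality into contraction, without strong convexity. Its proof uses the operator on vector fields from the Helffer–Sjöstrand method [HS94].

**Theorem 5.1.** *Let $V$ be smooth and convex, and let $\mu\propto e^{-V}$ have Poincaré constant $C_P$. Run two solutions of $dX=-\nabla V(X)\,dt+\sqrt2\,dB$ with the same Brownian motion, from independent samples of $\mu$. Then*
$$\mathbb E\|X_t-X_t'\|^2\le2nC_P\,e^{-t/(2C_P)}.$$

**Proof.** Put $H=\nabla^2V$. For a smooth, compactly supported vector field $u$, define
$$\mathcal E(u)=\mathbb E_\mu\big(\|\nabla u\|^2+u^THu\big),\qquad g=u\cdot\nabla V-\operatorname{div}u.$$
Integration by parts gives $\mathbb Eg=0$, $\mathbb E(Xg)=\mathbb Eu$, and
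$$\mathbb Eg^2=\mathbb E\big(\operatorname{tr}((\nabla u)^2)+u^THu\big)\le\mathcal E(u).$$
Since $\operatorname{Cov}\mu\preceq C_PI$, Cauchy–Schwarz gives $\|\mathbb Eu\|^2\le C_P\mathcal E(u)$. Adding the Poincaré inequality for the coordinates of $u$ yields
$$\mathbb E\|u\|^2\le2C_P\,\mathcal E(u).\tag{2}$$

Let $J_t$ be the derivative of $X_t$ in its starting point, so $\dot J_t=-H(X_t)J_t$. On matrix-valued functions in $L^2(\mu)$, consider the Feynman–Kac semigroup
$$(\mathcal S_tA)(x)=\mathbb E_x[J_t^TA(X_t)J_t].$$
It is self-adjoint. Its quadratic form is the closure of
$$\mathbb E_\mu\big(\|\nabla A\|^2+\operatorname{tr}(A^THA)+\operatorname{tr}(AHA^T)\big)$$
on smooth, compactly supported $A$. The last term is nonnegative. By (2) applied to each column, the form is at least $\mathbb E\|A\|^2/(2C_P)$. Hence
$$\mathbb E\|J_t\|^2=\langle I,\mathcal S_tI\rangle\le ne^{-t/(2C_P)}.$$
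To finish, fix the Brownian path and apply the Poincaré inequality to the map $X_0\mapsto X_t$. ∎

## 6 Sampling

Fix $U$ of size $N$ and width $\beta$. Call $(q,\Sigma)$ *admissible* if $1/N\le q\le N^{10}$ and $\Sigma/100\preceq\operatorname{Cov}\mu_q\preceq100\Sigma$.

For an admissible pair we work in the coordinates $\Sigma^{-1/2}x$, and write $\mu$ for the transformed measure. Reusing the symbols $v_j$ and $\theta$, its potential is
$$V(x)=\tfrac q2x^T\Sigma x-\theta\cdot x+\sum_jc_je^{v_j\cdot x},\qquad\|v_j\|\le10\beta.$$
The eigenvalues of $\Sigma$ lie in $[N^{-11},100N]$, and $\mu$ has Poincaré constant $O(\log N)$.

Set $\nu=N^{-20}$. The walk has horizon $\tau=hT=C\log^2N$ and step size $h=N^{-\Theta(1)}$, with constants fixed in Lemma 6.4.

The map $(I+h\nabla V)^{-1}$ is smooth and nonexpansive. So if $\tilde X_t$ satisfies (1) with residuals $r_t$, then
$$\|\tilde X_T-X_T\|\le\|\tilde X_0-X_0\|+\sum_t\|r_t\|.\tag{3}$$

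We allow walks of up to $2T$ steps. Write $\zeta=(x,w)$, $u_{jt}=v_j\cdot X_t$ and $D_{jt}=c_je^{u_{jt}}$. Then
$$\|X_t\|^2+\sum_jD_{jt}\le N^{O(1)}(1+\|\zeta\|)^2.\tag{4}$$
For the first term, compare the walk with the constant sequence at the minimizer of $V$. For the second, $X_t$ minimizes $V(y)+\|y-X_{t-1}-\sqrt{2h}\,w_t\|^2/(2h)$, and we compare with $y=0$.

### 6.1 Smoothness of the walk

**Lemma 6.1.** *Let $\kappa=160\beta\sqrt\tau$. For every $\zeta$ and $p\ge1$,*
$$\|\nabla_\zeta^pu_{jt}\|\le\kappa^pp!.$$
*Moreover $\|\langle\nabla^pX_t,\xi\rangle\|\le\kappa^pp!\,\|\xi\|$ for every tensor $\xi$ of order $p$.*

**Proof.** Put $y_t=\langle\nabla^pX_t,\xi\rangle$. Let $A_p$ be the least constant such that, for all $t$ and $\xi$,
$$\|y_t\|^2+h\sum_{1\le s\le t}\sum_jD_{js}(v_j\cdot y_s)^2\le A_p^2\|\xi\|^2.\tag{5}$$
Then $\|\nabla^pu_{jt}\|\le g_p:=10\beta A_p$.

For $p=1$, (3) gives $\|y_t\|\le\sqrt{1+4\tau}\,\|\xi\|$. Differentiate (1), take the inner product with $2y_t$, and sum over $t$. This bounds the left side of (5) by $2(1+4\tau)\|\xi\|^2$. Thus $A_1\le4\sqrt\tau$.

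For $p\ge2$ we have $y_0=0$ and
$$y_t-y_{t-1}+hq\Sigma y_t+h\sum_jD_{jt}\big(v_j\cdot y_t+\langle R_{jt},\xi\rangle\big)v_j=0.$$
Here $R_{jt}=\sum_{\mathcal P}\bigotimes_{B\in\mathcal P}\nabla^{|B|}u_{jt}$, where $\mathcal P$ runs over partitions of $\{1,\dots,p\}$ into at least two blocks. The same inner product, with $2|ab|\le a^2+b^2$, bounds the left side of (5) by
$$h\sum_{s,j}D_{js}\langle R_{js},\xi\rangle^2.$$

Fix a partition and one of its blocks $B_1$. Let $\xi_\iota$ be the slices of $\xi$ obtained by fixing the indices outside $B_1$. By Cauchy–Schwarz,
$$\Big\langle\bigotimes_B\nabla^{|B|}u_{js},\xi\Big\rangle^2\le\prod_{B\ne B_1}g_{|B|}^2\sum_\iota\langle\nabla^{|B_1|}u_{js},\xi_\iota\rangle^2.$$
Sum with weights $hD_{js}$ and apply (5) to each slice. The triangle inequality over partitions then gives
$$g_p\le\sum_{\mathcal P}\prod_{B\in\mathcal P}g_{|B|}.$$

Let $f_p=\sum_{l\le p}g_l/(\kappa^ll!)$. Then $f_1\le1/4$ and $f_p\le1/4+e^{f_{p-1}}-1-f_{p-1}$. By induction $f_p\le1/2$, which proves both claims. ∎

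### 6.2 Pseudorandom noise

Let $K\ge2$ be an integer. Call a random vector *$K$-Gaussian* if any $2K^2$ of its coordinates are independent standard Gaussians.

**Lemma 6.2.** *Let $\lambda\le c/(\kappa K)$ for a small constant $c$. Fix $\zeta$, and let $X(y)$ be the endpoint of the walk after adding $\lambda y$ to its first $T$ noise vectors. There is a polynomial map $\tilde X$ of degree at most $K$ such that every $K$-Gaussian $Y$ satisfies*
$$\mathbb E\|X(Y)-\tilde X(Y)\|^2\le e^{-K/4}N^{O(1)}(1+\|\zeta\|)^4.$$

**Proof.** A tilde denotes Gaussian orthogonal projection onto polynomials in $y$ of degree at most $K$. Fix $j,t$, and set $f=u_{jt}-\mathbb Eu_{jt}(G)$ and $E=e^f$. Then $D_{jt}=\bar D_{jt}E$ for a constant $\bar D_{jt}$. By Jensen's inequality and (4), $\bar D_{jt}\le N^{O(1)}(1+\|\zeta\|)^2$.

*Estimates for Gaussian $y$.* Put $\alpha=\kappa\lambda\le c/K$. Lemma 6.1 gives
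$$\|\nabla^pf\|\le\alpha^pp!,\qquad\|\nabla^pE\|\le E\,(2\alpha)^pp!.$$
The second bound uses that $\prod_B|B|!$ sums to at most $2^pp!$ over all set partitions. It follows that
$$\|f-\tilde f\|_2\le c^K,\qquad\|E-\tilde E\|_2\le2(2c)^K.$$
For $1\le p\le K$, the degree-$p$ part of $f$ has norm at most $(\alpha\sqrt K)^p$. Hypercontractivity and Gaussian concentration give
$$\|\tilde f\|_{8K}+\|f\|_{8K}\le Cc.$$
Interpolating between $L^2$ and $L^8$ gives $\|f-\tilde f\|_4\le c^{K/3}$.

Let $e_K$ be the degree-$K$ Taylor polynomial of the exponential. We have
$$|e_K(\tilde f)-e_K(f)|\le|f-\tilde f|\,e_K(|f|+|\tilde f|),\qquad|e^f-e_K(f)|\le|f|^Ke^{|f|}.$$
For small $c$, Hölder's inequality now yields
$$\mathbb E\big(e_K(\tilde f)-\tilde E\big)^2\le64^{-K},\qquad\mathbb E(2\tilde f)^{2K}\le16^{-K}.$$

*Transfer to $Y$.* Both integrands are polynomials of degree at most $2K^2$, so both bounds hold for $Y$. By Markov's inequality, outside an event of probability $N^{O(1)}16^{-K}$,
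$$|e^{\tilde f}-\tilde E|\le3\cdot2^{-K}\quad\text{for all }j,t.$$

Equation (1) is affine in the variables $X_t$, $D_{jt}$ and $y$. Projecting it shows that $\tilde X_t$ satisfies (1) with residual
$$h\sum_j\bar D_{jt}\big(e^{\tilde f}-\tilde E\big)v_j,$$
where $f$ and $E$ depend on $j,t$. Off the exceptional event, (3) gives the required bound.

On the exceptional event use Cauchy–Schwarz. The fourth moment of $X(Y)$ is bounded by (4). That of $\tilde X(Y)$ equals its Gaussian value, which obeys the same bound up to a factor $9^K$. The contribution is at most $(3/4)^KN^{O(1)}(1+\|\zeta\|)^2$. ∎

An *observable* is a function of $w$ that is the constant 1, a coordinate of $F(x,w)$, or a coordinate of $F(F(x,w)+v,w')$. Its parameters $x,v,w'$ are fixed. The last form is a walk of $2T$ steps, since $v$ can be absorbed into the noise.

**Lemma 6.3.** *For each constant $A$ there is an explicit random vector $W$, generated from $O(\beta^2\log^7N)$ bits, with the following property. If $g_1,g_2$ are observables whose parameters have norm at most $B$, then*
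$$|\mathbb E(g_1g_2)(W)-\mathbb E(g_1g_2)(G)|\le N^{-A}(1+B)^4.$$

**Proof.** Take $K$ to be a large multiple of $\log N$, and put $L=\lceil(\kappa K/c)^2\rceil$. Consider $L^{-1/2}\sum_{l\le L}Y_l$ with independent $K$-Gaussian $Y_l$.

Replace the summands by true Gaussians one at a time, conditioning on the others. Lemma 6.2 applies both before and after each replacement. The product of the two approximating polynomials has the same mean in both cases. The total error is therefore at most $Le^{-K/8}N^{O(1)}(1+B)^4$.

To construct $Y_l$, evaluate a random polynomial of degree less than $2K^2$ at distinct points of $\mathbb F_{2^b}$, where $b=O(\log N)$. Use the values as the leading bits of numbers in $[0,1]$, append independent uniform bits, and apply the Gaussian quantile function. The result is $K$-Gaussian.

Using the midpoint in place of the appended bits changes each coordinate by $2^{-\Omega(b)}$ in $L^2$. This is negligible by (3) and (4). The resulting vector $W$ uses $2K^2bL=O(\beta^2\log^7N)$ bits. ∎

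We take $A$ large enough that these errors are below $\nu^6$ in every use below.

### 6.3 Getting a good start

Regard $\Phi(x)=F(x,\cdot)$ as an element of the Gaussian $L^2$ space. Define
$$\operatorname{err}(x)=\big\|\Phi(x)-\mathbb E_{Y\sim\mu}\Phi(Y)\big\|_2.$$
This function is 1-Lipschitz. Call $x$ *bounded* if its norm in the original coordinates is at most $N^3$. An *anchor* is a bounded point with $\operatorname{err}(x)\le\nu$.

**Lemma 6.4.** *The constants in $\tau$ and $h$ can be chosen so that, for $Y\sim\mu$:*

1. *the law of $F(Y,G)$ is within $\nu^3$ of $\mu$ in 2-Wasserstein distance;*
2. *$\|\operatorname{err}(Y+v)\|_2\le\nu^3$ whenever $\|v\|\le\nu$.*

*Consequently, for an anchor $x$, the law of $F(x,G)$ is within $2\nu$ of $\mu$.*

**Proof.** Let $\bar X$ be the stationary diffusion. Reversibility and Lemma 4.3 give
$$\mathbb E\|\nabla V(\bar X_s)-\nabla V(\bar X_0)\|^2\le2s\,\mathbb E\|\nabla^2V\|^2\le sN^{O(1)}.$$
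So $\bar X_{th}$ satisfies (1), driven by the normalized Brownian increments, with residuals of $L^2$ norm $h^{3/2}N^{O(1)}$. By (3), the walk ends within $\tau\sqrt h\,N^{O(1)}$ of the diffusion. Together with Theorem 5.1, this gives the first claim and $\|\operatorname{err}(Y)\|_2\le\nu^4$.

By convexity, the density of $Y+v$ relative to $\mu$ at a point $y$ is at most $e^{v\cdot\nabla V(y)}$. By Lemma 4.3, $\|\nabla V(Y+v)\|\le1/\nu$ except with probability $e^{-N}$. Since $\operatorname{err}(y)\le\|y\|+N^{O(1)}$, the second claim follows. The consequence follows from the triangle inequality. ∎

**Lemma 6.5.** *Given a bounded $x$ with $\operatorname{err}(x)\le2\nu$, an anchor can be found in time $\exp(O(\beta^2\log^7N))$.*

**Proof.** Let $Y\sim\mu$, $z=F(x,W)$ and $y=F(Y,W)$. With Gaussian noise in place of $W$, Lemma 6.4 gives
$$\|z-y\|_2\le3\nu,\qquad\|\operatorname{err}(y+v)\|_2\le2\nu^3\quad(\|v\|\le\nu).$$
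The squares of these norms are averages of quadratic expressions in observables. By Lemma 6.3, the bounds hold for $W$ with $4\nu$ and $3\nu^3$. The second moment of $z$ transfers in the same way.

Let $\mathbf e_1,\dots,\mathbf e_n$ be the standard basis. By Markov's inequality, with probability at least $0.9$:

- $z$ is bounded;
- $\|z-y\|\le20\nu$;
- $\operatorname{err}(y+v)\le\nu^2$ for $v=0,\nu\mathbf e_1,\dots,\nu\mathbf e_n$.

By Lemma 6.1, the first-order Taylor remainder of $\Phi$ at displacement $v$ is at most $\kappa^2\|v\|^2$. On this event, therefore, $\|\partial_l\Phi(y)\|_2\le3\kappa^2\nu$ for every $l$. Hence
$$\operatorname{err}(z)\le\nu^2+60\sqrt n\,\kappa^2\nu^2+400\kappa^2\nu^2\le\nu/10.$$
Since $z$ depends only on $W$, at least 90% of the seeds give a bounded point with error at most $\nu/10$.

Enumerate the seeds. For all pairs of bounded outputs, estimate $\|\Phi(z)-\Phi(z')\|_2$ to within $\nu/10$ by Lemma 6.3. Choose a bounded $z$ whose estimated distance is at most $3\nu/10$ from the outputs of more than half the seeds. Such a point exists, and it satisfies $\operatorname{err}(z)\le\nu/2$. ∎

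**Lemma 6.6.** *An anchor can be carried along any segment of admissible pairs in time $\exp(O(\beta^2\log^7N))$.*

**Proof.** In the original coordinates, the walk is
$$X_t+h\Sigma(\nabla U(X_t)+qX_t)=X_{t-1}+\sqrt{2h}\,\Sigma^{1/2}w_t.$$
Change $(q,\Sigma)$ by at most $\gamma$. By (4), the old trajectory satisfies the new recursion with residuals $\gamma N^{O(1)}(1+\|\zeta\|)^2$. The measure $\mu_q$ changes by $\gamma N^{O(1)}$ in total variation, and the norm changes by a factor $1+\gamma N^{O(1)}$.

By (3) and Lemma 4.3, for a suitable $\gamma=N^{-O(1)}$ an old anchor has new error at most $2\nu$. Divide the segment into $N^{O(1)}$ such steps and apply Lemma 6.5 after each. ∎

### 6.4 Proof of the integration theorem

**Proof of Theorem 1.4.** Start with $q=N^{10}$ and $\Sigma=I/q$. This pair is admissible by Lemma 4.3. Each step of the walk contracts distances by $1/(1+h)$, so the origin is an anchor. Convexity and Jensen's inequality give
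$$\log Z(q)=\tfrac n2\log(2\pi/q)-U(0)\pm O(N^{-4}).$$

Given an anchor $x$, compute the first two moments of $F(x,W)$ by enumerating seeds. By Lemmas 6.3 and 6.4, in the original coordinates they are within $O(N^{-17})$ of those of $\mu_q$. In particular we obtain a matrix $\hat\Sigma$ within a factor 2 of the covariance.

Use Lemma 6.6 to move to $(q,\hat\Sigma)$, and then to $(q',\hat\Sigma)$, where $q'=\max(q-N^{-6},1/N)$. The first segment is admissible by convexity. For the second, note that
$$-\frac{d}{dq}\log Z(q)=\tfrac12\mathbb E_{\mu_q}\|X\|^2\le10N^4.\tag{6}$$
So $\mu_q\le2\mu_{q''}$ for $q''\in[q',q]$, and Lemma 4.2 gives admissibility.

Repeat until $q=1/N$, and integrate (6) by a Riemann sum. The integrand is monotone, so the discretization error is $O(N^{-2})$. The moment errors contribute $O(N^{-7})$. ∎

## 7 Analysis of the volume algorithm

In Sections 7.1 and 7.2, $P$ is near-isotropic, $k\le n/8$, and $X$ is uniform in $P$. For a set $S$ of constraints, let $A_S$ have rows $a_i$, $i\in S$. Let $\Gamma_S=A_SA_S^T$, and let $\Pi_S$ be the projection onto the span of these rows.

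### 7.1 The facets near a random point

**Lemma 7.1.** *There is a constant $c_1>0$ such that, with $\delta_0=c_1k/(n\Lambda)$, the following holds with probability $1-O(\varepsilon)$. For every $S$,*
$$\sqrt{\det\Gamma_S}\le2e^{k\Lambda}\prod_{i\in S}\frac{s_i(X)}{\delta_0}.$$

**Proof.** We follow $X$ through $k$ steps of the barycentric subdivision. Set $F_0=P$ and $Y_0=X$, and let $z_j$ be the centroid of $F_j$. The ray from $z_j$ through $Y_j$ leaves $F_j$ at a point $Y_{j+1}$ of a facet $F_{j+1}$. Write $Y_j=(1-r_j)z_j+r_jY_{j+1}$.

The ratios $r_j$ are independent, with $\Pr(r_j\le r)=r^{n-j}$. Given $F_0,\dots,F_j$ and $r_0,\dots,r_{j-1}$, the point $Y_j$ is uniform on $F_j$. Put $R_j=r_0\cdots r_{j-1}$ and $\lambda_j=R_j(1-r_j)$. Then
$$X=\sum_{j<k}\lambda_jz_j+R_kY_k.$$
The variables $-(n-j)\log r_j$ are standard exponentials. So with probability $1-O(\varepsilon)$,
$$R_k\ge\tfrac12,\qquad\sum_{j<k}\lambda_j\ge\frac{k}{4n},\qquad\min_j\lambda_j\ge2^{-\Lambda}.$$

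*Comparing centroids.* Fix $i$ and $j<k$, and consider the event
$$\{R_k\ge1/2,\ s_i(z_k)>2\Lambda s_i(z_j)\}.$$
Given the faces and ratios, $s_i(Y_k)\ge s_i(z_k)$ with probability at least $1/e$. If both occur, then $s_i(Y_j)\ge R_ks_i(Y_k)>\Lambda s_i(z_j)$. This has probability at most $2e^{-\Lambda/2}$. A union bound shows that, with probability $1-O(\varepsilon)$,
$$s_i(X)\ge\sum_{j<k}\lambda_js_i(z_j)\ge\frac{k}{8n\Lambda}\,s_i(z_k)\quad\text{for all }i.\tag{7}$$

*Cells.* Partition $P$ according to $F_1,\dots,F_k$ and the dyadic interval containing each $\lambda_j$. The $\lambda_j$ are affine functions on $\operatorname{conv}(z_0,\dots,z_{k-1},F_k)$, so each cell is convex up to a null set.

At most $(m\Lambda)^k$ cells have all $\lambda_j\ge2^{-\Lambda}$. Thus, with probability $1-O(\varepsilon)$, the cell of $X$ has relative volume at least $e^{-k\Lambda}$. Let $z$ be its centroid. Within the cell, $Y_k$ is uniform and independent of the $\lambda_j$. So (7) gives
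$$s_i(z)\le2s_i(X)+s_i(z_k)\le\frac{10n\Lambda}{k}\,s_i(X).\tag{8}$$

*Determinants.* Let $|S|=r\ge1$ and $\det\Gamma_S>0$, the other cases being trivial. By Markov's inequality, half the cell satisfies $\sum_{i\in S}s_i(x)/s_i(z)\le2r$. In the nonnegative coordinates $(s_i)_{i\in S}$, this region is a simplex of volume at most $(2e)^r\prod_Ss_i(z)$.

By Theorem 4.1(2), the density of these coordinates under the uniform measure on $P$ is at most $C^r/\sqrt{\det\Gamma_S}$. Therefore
$$\tfrac12e^{-k\Lambda}\le\frac{(2eC)^r\prod_{i\in S}s_i(z)}{\sqrt{\det\Gamma_S}}.$$
Combining this with (8) proves the lemma. ∎

**Lemma 7.2.** *With probability $1-O(\varepsilon)$, every $S$ satisfies $\|\Pi_SX\|^2\le C\Lambda^3|S|$.*

**Proof.** We use Eldan's stochastic localization [Eld13]. Apply Theorem 4.1(3), with $t=c/\Lambda^2$, to the isotropic normalization of $X$. Let $\mathcal G$ be the event there. It has probability at least $1-\varepsilon$.

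The conditional mean is a martingale with diffusion matrix $A_s$. The conditional law at time $t$ is $t$-strongly logconcave, hence subgaussian with variance parameter $1/t$. Stopping the martingale if $A_s\preceq2I$ fails, we get
$$\mathbb E\big[\mathbf 1_{\mathcal G}\,e^{v\cdot(X-\mathbb EX)}\big]\le e^{C\Lambda^2\|v\|^2}.$$
For $|S|=r\ge1$, take a $1/2$-net of size at most $5^r$ in the unit sphere of the span. It follows that
$$\Pr(\mathcal G,\ \|\Pi_SX\|^2>C\Lambda^3r)\le5^re^{-\Lambda r}.$$
Sum over the at most $m^r$ sets of each size. ∎

### 7.2 The decomposition

Let $\Psi(x)$ be the probability that Test$(x)$ accepts.

**Lemma 7.3.** $\displaystyle\int\Psi(x)e^{-\|x\|^2/(2N)}dx=(1\pm O(\varepsilon))\operatorname{vol}(P)$.

**Proof.** We use the Chernoff bound for a Poisson variable of mean $Me^u$. The probability that it is at most $M$ (for $u\ge0$), or at least $M$ (for $u\le0$), is at most $\exp(-M(e^u-1-u))$. Note also that $\delta\rho_i\le1$ and $\|d_i\|\le\rho_i$.

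*Upper bound.* If $x$ violates a constraint by $u$, its wall count shows that $\Psi(x)\le e^{-Mu^2/2}$. All slacks at the centroid are at least $C_0^{-1/2}$. So relaxing every constraint by $u$ multiplies the volume by at most $e^{Cnu}$. Hence
$$\int\Psi\le\operatorname{vol}(P)\int_0^\infty e^{Cnu}\,Mu\,e^{-Mu^2/2}du\le(1+\varepsilon)\operatorname{vol}(P).$$

*Lower bound.* The Gaussian factor is at least $1-\varepsilon$ on $P$. All but an $O(\varepsilon)$ fraction of $P$ satisfies the conclusions of Lemmas 7.1 and 7.2 and has all slacks at least $\eta$. Fix such an $x$.

The test makes at most $\varepsilon/\eta$ draws. So with probability $1-O(\varepsilon)$:

- every count is at most $1/\eta$ times its mean;
- every count with mean at least $1/\eta$ is nonzero;
- every wall count is at most $M$.

We show that the test then accepts.

The first slab means for each constraint are at most $\eta$. Passing to the next level doubles the exponent, and this happens only if both previous means were below $1/\eta$. So all slab means are at most $e\eta^{-3}$. Pin means are at most $\eta^{-4}$. Thus all counts are at most $\eta^{-5}$.

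It remains to bound $|S|$. A nonzero count has mean at least $\eta$. So each $i\in S$ satisfies
$$|d_i\cdot x|\ge\Lambda^2\rho_i\qquad\text{or}\qquad s_i(x)\le\Lambda\delta\rho_i=\delta_0\rho_i/4.\tag{9}$$

Consider the Gaussian variables $y_i=a_i\cdot G+\eta G_i'$ for $i\in S$, in the order of insertion, where $G'$ is an independent standard Gaussian vector. Their covariance is $\Gamma_S+\eta^2I$. The conditional variance of $y_i$ given its predecessors is $\rho_i^2$. At the value $y=A_Sx$, its prediction error is $d_i\cdot x$. Therefore
$$\sum_{i\in S}\frac{(d_i\cdot x)^2}{\rho_i^2}=x^TA_S^T(\Gamma_S+\eta^2I)^{-1}A_Sx\le\|\Pi_Sx\|^2\le C\Lambda^3|S|.$$
For large $C_2$, at most half of $S$ satisfies the first alternative in (9).

Let $S'$ be the rest. Conditioning on fewer variables increases conditional variances. Using this, Lemma 7.1, and $\eta\le s_i(x)/\delta_0\le\rho_i/4$ on $S'$, we get
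$$\prod_{i\in S'}\rho_i^2\le\det(\Gamma_{S'}+\eta^2I)=\sum_{J\subseteq S'}\eta^{2|S'\setminus J|}\det\Gamma_J\le2^{|S'|}\cdot4e^{2k\Lambda}\prod_{i\in S'}\frac{\rho_i^2}{16}.$$
So $8^{|S'|}\le4e^{2k\Lambda}$. This gives $|S'|\le2k\Lambda$ and $|S|\le4k\Lambda$. ∎

**Lemma 7.4.** *There are at most $\exp(O(k\Lambda^2))$ accepting transcripts. For each, $U_\omega$ has size $N$ and width $O(n^{1/3})$.*

**Proof.** A transcript is determined by the positions and values of its nonzero counts. There are at most $5|S|\le20k\Lambda$ of these, each described by $O(\Lambda)$ bits. This also lets us enumerate the transcripts.

The potential has at most $1/\eta$ terms. Their coefficients are at most $M$, because $0\in P$. Their exponent vectors have norm at most $\eta^{-2}$. The vector $\theta$ is the sum of these vectors weighted by the counts, so $\|\theta\|\le\eta^{-8}$.

For the width, fix $q\ge1/N$ and let $\sigma(v)$ be the standard deviation of $v\cdot x$ under $\mu_q$. The pin terms contribute at least $\eta^{-2}A_S^TA_S$ to the Hessian everywhere. By Brascamp–Lieb,
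$$\sigma(A_S^Ty)\le\eta\|y\|\quad\text{for all }y.$$
Let $J\subseteq S$ be the set pinned before constraint $i$. Then $a_i-d_i=\eta^{-2}A_J^TA_Jd_i$ and $\eta^{-2}\|A_Jd_i\|^2\le\rho_i^2$. Hence $\sigma(a_i-d_i)\le\rho_i$.

If $i\in S$, then $\sigma(a_i)\le\eta\le\rho_i$.

If $i\notin S$, the slab terms with $l=0$ are present. Lemma 4.3 then gives
$$\mathbb E\exp\big(|d_i\cdot x|/(\Lambda^2\rho_i)\big)\le N^{O(1)},$$
so $\sigma(d_i)=O(\Lambda^3\rho_i)$.

In both cases $\sigma(a_i)+\sigma(d_i)=O(\Lambda^3\rho_i)$. Every exponent therefore has standard deviation $O(\Lambda^3/\delta)=O(n^{1/3})$. ∎

### 7.3 Proof of the main theorems

**Proof of Theorem 1.1.** First let $P$ be near-isotropic. If $k>n/8$, exact triangulation takes $m^{O(n)}\le\exp(O(k\Lambda))$ polynomial-time operations. Otherwise Lemmas 7.3 and 7.4 and Theorem 1.4 give relative error $O(\varepsilon)$ in time
$$\exp(O(k\Lambda^2))\cdot\exp(O(n^{2/3}\log^7N))=\exp(O(n^{2/3}\Lambda^7)).$$
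Rescaling $\varepsilon$ proves the theorem in this case.

For general $P$ we round along a chain of bodies, as in [DFK91]. Use linear programming to find a cube $Q_0\subseteq P$ whose dilate by $2^{\langle P\rangle^{O(1)}}$ contains $P$. Take its center as the origin, and let
$$P_j=P\cap(1+1/n)^jQ_0.$$
This chain reaches $P$ in polynomially many steps. Also $P_j\subseteq P_{j+1}\subseteq(1+1/n)P_j$, so consecutive volumes differ by a factor of at most $e$.

The mean and covariance of $P_0$ are known. Suppose those of $P_j$ are known to small constant accuracy in the covariance norm. In the coordinates they define, $P_{j+1}$ is near-isotropic by Lemma 4.2.

To find its moments, take $u,u'\in\{0,\mathbf e_1,\dots,\mathbf e_n\}$ and consider
$$P'=\Big\{(x,y_1,y_2):x\in P_{j+1},\ 0\le y_1\le1+\frac{u\cdot x}{2R},\ 0\le y_2\le1+\frac{u'\cdot x}{2R}\Big\}.$$
This polytope lies between $P_{j+1}\times[0,\frac12]^2$ and $P_{j+1}\times[0,\frac32]^2$. By Lemma 4.2 it is also near-isotropic, if $C_0$ is large enough. Its volume is
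$$\operatorname{vol}(P_{j+1})\cdot\mathbb E\Big[\Big(1+\frac{u\cdot X}{2R}\Big)\Big(1+\frac{u'\cdot X}{2R}\Big)\Big].$$
So $O(n^2)$ volume estimates with relative error $n^{-O(1)}$ give the required moments of $P_{j+1}$. We round the affine maps to polynomially many bits and continue. At the end of the chain, we estimate the volume with error $\varepsilon$ and undo the affine map. ∎

**Proof of Theorem 1.2.** The Gaussian measure of $P$ is at least $e^{-O(n\log(n+1))}$. So intersecting $P$ with $[-H,H]^n$, where $H=C(n+\log(1/\varepsilon))$, causes relative error at most $\varepsilon$.

On $[-H,H]$, approximate $x^2/2$ to within $\varepsilon/n$ by a nonnegative convex piecewise linear function $\varphi$ with $(n/\varepsilon)^{O(1)}$ pieces. Define
$$P_t=\Big\{(x,y):x\in P\cap[-H,H]^n,\ y_j\ge\varphi(x_j)\text{ for all }j,\ \sum_jy_j\le t\Big\}.$$
By Fubini's theorem,
$$\int_{P\cap[-H,H]^n}e^{-\sum_j\varphi(x_j)}dx=\int_0^\infty e^{-t}\operatorname{vol}(P_t)\,dt.$$
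The function $\operatorname{vol}(P_t)$ is nondecreasing and at most $(2Ht)^n$. A Riemann sum with spacing $\varepsilon$ and $(n/\varepsilon)^{O(1)}$ terms therefore has relative error $O(\varepsilon)$. Estimate each nonzero term by Theorem 1.1 in dimension $2n$, and multiply by $(2\pi)^{-n/2}$. ∎

## 8 Conclusion

1. We have not obtained a polynomial-time or quasi-polynomial-time deterministic algorithm. Both questions remain open.
2. The exponent $2/3$ comes from guessing $O^*(n/\beta)$ facets and enumerating $O^*(\beta^2)$ seed bits. Generating the transcripts pseudorandomly is a natural route to a smaller exponent.
3. Theorem 1.4 is already quasi-polynomial when the width is polylogarithmic. The remaining obstacle is the sharp boundary of the polytope.
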